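# Shalom's spectral gap conjecture and cohomology below the rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ be an irreducible lattice in a product G of at least two non-compact simple groups over local fields of characteristic zero. No factor is assumed to have property (T). We prove that every unitary representation of Γ is the direct sum of one that extends to G and one with a spectral gap depending only on Γ. If Γ is cocompact or G is a Lie group, all unitary cohomology of Γ below the rank comes from G, as conjectured by Bader and Sauer. We deduce property (τ), Connes' character rigidity and, for Lie groups, property FW. The results apply in particular to cocompact irreducible lattices in SL₂(ℝ)×SL₂(ℝ).

## 1. Introduction

### Setting

Except in §2, $G=G_1\times\dots\times G_l$ with $l\ge2$. Each $G_i$ is one of the following:

- a connected non-compact simple Lie group with finite centre;
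- the group of points of a simply connected, absolutely almost simple, isotropic group over a non-archimedean local field of characteristic zero.

Let $r_i$ be the rank of $G_i$ and $r=\sum r_i$. The lattice $\Gamma<G$ is *irreducible*: $\Gamma G_i$ is dense in $G$ for every $i$. Passing to a finite cover, this includes all irreducible lattices in non-simple connected semisimple Lie groups with finite centre and no compact factors. Representations are unitary, strongly continuous and separable.

### Previous results

Garland's method [Ga], and refinements such as Oppenheim's [Op], prove property (T) together with the vanishing of unitary cohomology in a range of degrees. The model case is a lattice in a simple $p$-adic group, where the range is all positive degrees below the rank. For an irreducible lattice in a semisimple Lie group *with property (T)*, Bader and Sauer proved that all unitary cohomology below the rank comes from the ambient group [BS1, Theorem D]. Versions with $L^p$ coefficients are in [BBBS].

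If a factor of $G$ fails property (T), so does $\Gamma$, and criteria of Garland's type cannot apply. *Shalom's spectral gap conjecture* predicts that $G$ is the only source of this failure: a representation of $\Gamma$ with almost invariant vectors should have a nonzero subrepresentation that extends to $G$. See [BS2, §1 and §3.4.1] for the conjecture and its consequences. Bader and Sauer also conjectured, directly after their Theorem D, that property (T) can be replaced there by rank at least two.

To my knowledge, the best results without property (T) are the following.

- Shalom [Sh] proved the analogue for *reduced* cohomology in degree one. Bader and Sauer [BS1, Theorem C] treated representations already known to extend to $G$.
- Lubotzky–Zimmer [LZ] and Bekka–Louvet [BL] obtained spectral gap results when some factor has property (T).
- Property (τ) is known with respect to congruence subgroups (Clozel [Cl]). The congruence subgroup problem is open for many of our lattices.
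- Character rigidity is known when some factor has property (T), by work of Bekka, Peterson, Boutonnet–Houdayer and [BBHP, BBH]. It is also known for non-uniform lattices, by Peterson–Thom and [DGGHL].
- Stabilizers of actions were studied through spectral gap by Bader–Gelander–Levit [BGL], and in the recent work of Machado–Yifrach [MY] on the Stuck–Zimmer conjecture. The Stuck–Zimmer property of $\Gamma$ follows from Corollary C below, but I claim no novelty for it.

### New results

Let $(\rho,V)$ be a representation of $\Gamma$, and let $\mathcal M=\rho(\Gamma)''$. Call a central projection $p\in\mathcal M$ *extendable* if $\rho|_{pV}$ extends to a representation of $G$ with values in $p\mathcal M$. Central subprojections and orthogonal sums of extendable projections are extendable, so there is a largest one. Let $V_0$ be its range, equipped with such an extension, and put $V_1=V_0^\perp$. Note that $V^\Gamma\subset V_0$.

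**Theorem A.**

1. There are a finite set $S\subset\Gamma$ and $\varepsilon>0$ such that, for every representation $(\rho,V)$ of $\Gamma$,
$$\max_{s\in S}\|\rho(s)v-v\|\ge\varepsilon\|v\|\qquad\text{for all }v\in V_1 .$$
In particular, if $V$ has almost invariant vectors then $V_0\neq0$.
2. Restriction to $\Gamma$ is a homeomorphism from an open neighbourhood of the trivial representation in the unitary dual $\widehat G$ onto an open neighbourhood of the trivial representation in $\widehat\Gamma$.

**Theorem B.** Suppose that $\Gamma$ is cocompact or that $G$ is a Lie group. For every representation $V$ of $\Gamma$ and every $j<r$, we have $H^j(\Gamma,V_1)=0$, and the natural maps
$$H^j_c(G,V_0)\to H^j(\Gamma,V_0)\to H^j(\Gamma,V)$$
are isomorphisms.

**Corollary C.** If $\rho(\Gamma)''$ is a finite von Neumann algebra, then $V_0=V^\Gamma$. Consequently:

1. The finite-dimensional representations of $\Gamma$ without invariant vectors have a uniform spectral gap. In particular, $\Gamma$ has property (τ).
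2. $\Gamma$ is character rigid: every extremal trace on $\Gamma$ either vanishes off the centre or is the normalized character of a finite-dimensional irreducible representation.

**Corollary D.** Suppose that $G$ is a Lie group.

1. For every transitive $\Gamma$-set $X$ and every finite $D\subset X$ with $|D|\le|X|/2$, we have $\max_{s\in S}|sD\,\triangle\, D|\ge\varepsilon^2|D|/2$. In particular, co-amenable subgroups of $\Gamma$ have finite index.
2. $\Gamma$ has property FW: every action on a CAT(0) cube complex has bounded orbits.

The two parts of Corollary C were conjectured by Lubotzky and by Connes respectively (see [BS2]). Corollary D(2) was conjectured by Cornulier [Co].

### Method

We induce $V$ to $G$ and consider sections that are spectrally close to being invariant under one factor. Taking the pointwise inner product with a fixed section turns out to be an operator of Schatten class $S_4$ on this space, with a bound independent of $V$. A second factor contracts the non-constant part of this operator. Hence sections that are nearly invariant under both factors have *exactly* constant inner products, and evaluation at the identity embeds a representation of $G$ into $V$.

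Lemma 2.2 is in the spirit of the multiplicity arguments of Sarnak–Xue [SX] and Kelmer–Sarnak [KS]. Playing two commuting factors against each other goes back to Margulis [Ma] and Shalom [Sh]. Tensoring with $L^2_0(\Gamma\backslash G)$ to study restrictions to $\Gamma$ appears in Cowling–Steger [CS].

## 2. Nearly invariant sections have constant inner products

In this section $G$ is any locally compact second countable group and $\Gamma$ is a lattice. Let $Y=\Gamma\backslash G$, with invariant probability measure $m$, and let $\sigma$ be the representation of $G$ on $L^2_0(Y)$.

For a representation $(\rho,V)$ of $\Gamma$, the induced representation $(\pi,I(V))$ consists of the measurable maps $F:G\to V$ with $F(\gamma x)=\rho(\gamma)F(x)$ and $\|F\|^2=\int_Y|F|^2\,dm<\infty$. The action is $(gF)(x)=F(xg)$. Here $|F|$ is the pointwise norm, a function on $Y$, and $\|F\|_4$ denotes its $L^4$ norm. Put
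$$B(F,F')(x)=\langle F(x),F'(x)\rangle,\qquad B_0(F,F')=B(F,F')-\langle F,F'\rangle .$$
These are continuous, $G$-equivariant, sesquilinear maps into $L^1(Y)$.

If $\rho$ is the restriction of a representation of $G$, then replacing $F$ by $x\mapsto\rho(x)^{-1}F(x)$ gives an isomorphism
$$I(V)\cong L^2(Y)\otimes V=V\oplus(\sigma\otimes V) \tag{1}$$
which preserves pointwise inner products.

### One averaging operator

Let $\mu=\nu*\nu$, where $\nu$ is a symmetric probability measure on $G$. Assume that $\|\sigma(\mu)\|\le\theta$ with $0<\theta<1$, and put
$$\lambda=\theta^{1/5}.$$
The operator $A=\pi(\mu)$ on $I(V)$ satisfies $0\le A\le1$. Let $E$ be its spectral subspace for $[\lambda,1]$. Let $P$ be the averaging operator of $\mu$ on functions on $Y$. By convexity,
$$|A^nF|\le P^n|F|,\qquad |A^nF|^2\le P^n(|F|^2). \tag{2}$$
The constants $C_1,C_2,C_3$ below depend only on $\theta$.

**Lemma 2.1.** For $F\in E$ we have $\|F\|_4\le C_1\|F\|$.

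*Proof.* Let $\|F\|=1$, let $D\subset Y$ be measurable, and put $F'=1_DF$. By (2), the spectral gap of $P$, and Cauchy–Schwarz,
$$\langle A^nF',F'\rangle\le\langle P^n|F'|,|F'|\rangle\le\Big(\int|F'|\Big)^2+\theta^n\|F'\|^2\le(m(D)+\theta^n)\|F'\|^2 .$$
The projection onto $E$ is at most $\lambda^{-n}A^n$. Hence $\|F'\|^4=|\langle F',F\rangle|^2\le\lambda^{-n}\langle A^nF',F'\rangle$, and so
$$\int_D|F|^2\le\lambda^{-n}(m(D)+\theta^n).$$
For $D=\{|F|^2>2\lambda^{-n}\}$ this gives $m(D)\le\theta^n=\lambda^{5n}$. Therefore
$$\int|F|^4\le4+\sum_{n\ge0}4\lambda^{-2n-2}\lambda^{5n}<\infty.\qquad\square$$

**Lemma 2.2.** Let $F_1,\dots,F_N\in E$ be orthonormal, and put
$$Q(x)=\sup\Big\{\big|\textstyle\sum_j a_jF_j(x)\big|^2:\ a\in\mathbb C^N,\ \sum_j|a_j|^2=1\Big\}.$$
Then $\|Q\|_{L^2(Y)}\le C_2N^{2/5}$.

*Proof.* Let $n\ge0$ be minimal with $\theta^n\le1/N$. Then $\lambda^{-2n}\le(N/\theta)^{2/5}$. The operator $\lambda^nA^{-n}$ is a contraction of $E$. Put $U_j=\lambda^nA^{-n}F_j$ and
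$$R=\Big(\sum_{j,k}|P^nB_0(U_j,U_k)|^2\Big)^{1/2}.$$
Each $B_0(U_j,U_k)$ has mean zero, and its $L^2$ norm is at most $C_1^2$ by Lemma 2.1. Hence $\|R\|_2\le N\theta^nC_1^2\le C_1^2$.

Let $a$ be a unit vector and $U=\sum a_jU_j$, so that $\|U\|\le1$. By (2) and Cauchy–Schwarz, almost everywhere
$$\lambda^{2n}\Big|\sum_ja_jF_j\Big|^2=|A^nU|^2\le P^n(|U|^2)=\|U\|^2+\sum_{j,k}a_j\bar a_k\,P^nB_0(U_j,U_k)\le1+R .$$
The right side does not depend on $a$. Taking the supremum over a countable dense set of unit vectors gives $Q\le\lambda^{-2n}(1+R)$. ∎

Recall that $S_p$ is the space of compact operators whose singular values lie in $\ell^p$.

**Proposition 2.3.** Let $Z\in I(V)$ with $\|Z\|_4<\infty$. The operator $T:E\to L^2(Y)$ given by $TF=B(F,Z)$ lies in $S_4$, and $\|T\|_{S_4}\le C_3\|Z\|_4$.

*Proof.* $T$ is bounded by Lemma 2.1. For orthonormal $F_1,\dots,F_N\in E$,
$$\sum_j|\langle F_j(x),Z(x)\rangle|^2=\sup_{|a|=1}\Big|\Big\langle\sum_ja_jF_j(x),Z(x)\Big\rangle\Big|^2\le Q(x)\,|Z(x)|^2 .$$
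Integrating and using Lemma 2.2 gives $\sum_j\|TF_j\|^2\le C_2N^{2/5}\|Z\|_4^2$.

Thus, if the spectral subspace of $T^*T$ for $[t,\infty)$ has dimension at least $N$, then $t\le C_2N^{-3/5}\|Z\|_4^2$. So $T$ is compact, and its singular values satisfy $s_N^4\le C_2^2N^{-6/5}\|Z\|_4^4$. This is summable in $N$. ∎

### Two commuting averaging operators

Now assume the following.

**(H)** $G=H_1\times H_2\times H_3$, where $H_3$ may be trivial. For $i=1,2$ there is a measure $\mu_i=\nu_i*\nu_i$, with $\nu_i$ a symmetric probability measure on $H_i$, such that $\|\sigma(\mu_i)\|\le\theta$. The space $L^2_0(Y)$ has no nonzero finite-dimensional $H_2$-invariant subspace.

Put $A_i=\pi(\mu_i)$, and let $E_i\subset I(V)$ be the spectral subspace of $A_i$ for $[\lambda,1]$. It is invariant under the two factors other than $H_i$.

First we show that the spectral gap survives tensor products. For semisimple groups a qualitative statement of this kind is known [Go].

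**Proposition 2.4.** For every representation $\tau$ of $H_1$ we have $\|(\sigma\otimes\tau)(\mu_1)\|\le\lambda$.

*Proof.* Extend $\tau$ to $G$ trivially on $H_2\times H_3$, let $V$ be its space, and use (1). Put $E'=E_1\cap(\sigma\otimes V)$. For $v\in V$, the map
$$T_v:E'\to L^2_0(Y),\qquad F\mapsto\langle F(\cdot),v\rangle,$$
commutes with $H_2$, and it is compact by Proposition 2.3. The eigenspaces of $T_vT_v^*$ for nonzero eigenvalues are finite-dimensional and $H_2$-invariant, so $T_v=0$. As $v$ is arbitrary, $E'=0$. ∎

Put $\kappa=\theta^{1/11}$, so that $\lambda<\lambda^{1/2}<\kappa<1$. Let $W\subset I(V)$ be the range of the projection $1_{[\kappa,1]}(A_1)\,1_{[\kappa,1]}(A_2)$. Call a closed $G$-invariant subspace $U\subset I(V)$ *flat* if $|F|$ is almost everywhere constant for every $F\in U$.

**Theorem 2.5.** Under (H), for every representation $V$ of $\Gamma$, the closed linear span of $G\cdot W$ is flat.

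*Proof.* Fix $h\in H_2$. For $Z\in E_2$ define
$$\Phi(Z):E_2\to L^2_0(Y),\qquad\Phi(Z)F=B_0(F,hZ).$$
Since $\|hZ\|_4=\|Z\|_4$, Proposition 2.3 and Lemma 2.1 give
$$\|\Phi(Z)\|_{S_4}\le C_1C_3\|Z\|. \tag{3}$$

Every $g\in H_1$ preserves $E_2$ and commutes with $h$. Hence $\Phi(gZ)=\sigma(g)\Phi(Z)\pi(g)^{-1}$. Integrating gives
$$\Phi(A_1Z)=\mathcal A(\Phi(Z)),\qquad\text{where}\quad\mathcal A(T)=\int_{H_1}\sigma(g)\,T\,\pi(g)^{-1}\,d\mu_1(g).$$

On compact operators $E_2\to L^2_0(Y)$, the map $\mathcal A$ has norm at most $1$. On $S_2=L^2_0(Y)\otimes\overline{E_2}$ it has norm at most $\lambda$, by Proposition 2.4. By complex interpolation it has norm at most $\lambda^{1/2}$ on $S_4$.

Let $Z\in W$. For each $n$ write $Z=A_1^nZ_n$ with $Z_n\in W\subset E_2$ and $\|Z_n\|\le\kappa^{-n}\|Z\|$. By (3),
$$\|\Phi(Z)\|_{S_4}=\|\mathcal A^n\Phi(Z_n)\|_{S_4}\le C_1C_3\,(\lambda^{1/2}/\kappa)^n\|Z\|\longrightarrow0 .$$
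So $B_0(F,hZ)=0$ for all $F\in E_2$, $Z\in W$ and $h\in H_2$.

Since $E_2$ is invariant under $H_1\times H_3$, equivariance gives $B_0(F,gZ)=0$ for all $g\in G$. Using equivariance again, $B_0(g'Z',gZ)=0$ for all $Z,Z'\in W$ and $g,g'\in G$. By sesquilinearity and continuity, $B_0$ vanishes on the closed span of $G\cdot W$. ∎

The commutant $\mathcal M'=\rho(\Gamma)'$ acts pointwise on $I(V)$ and commutes with $G$. It therefore preserves $W$ and the closed span of $G\cdot W$. Define $V_0$ as in the introduction.

**Lemma 2.6.** Let $U\subset I(V)$ be flat and $\mathcal M'$-invariant. Evaluation at $e$ defines a $\Gamma$-equivariant isometry $J:U\to V$. The projection $p$ onto $JU$ is extendable, with extension $g\mapsto J\pi(g)J^{-1}$. Moreover $U\subset I(V_0)$.

*Proof.* The continuous maps in $U$ form a subspace invariant under $G$ and $\mathcal M'$. It is dense, by convolution with $C_c(G)$. For such $F$, flatness gives $|F(x)|=\|F\|$ for *every* $x$. So $JF=F(e)$ extends to an isometry on $U$.

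This isometry intertwines $\Gamma$, since $F(\gamma)=\rho(\gamma)F(e)$, and it intertwines $\mathcal M'$. Thus $p\in\mathcal M'\cap\mathcal M$. The operators $J\pi(g)J^{-1}p$ commute with $\mathcal M'$, so they lie in $p\mathcal M$. Hence $p$ is extendable and $JU\subset V_0$.

Finally, a continuous $F\in U$ satisfies $F(x)=J(xF)\in V_0$ for all $x$. By density, $U\subset I(V_0)$. ∎

## 3. Proof of Theorem A

We return to the setting of the introduction. Choose a symmetric probability measure $\nu_i$ on $G_i$ with strictly positive density. Put $\mu_i=\nu_i*\nu_i$ and $A_i=\pi(\mu_i)$. A representation $\tau$ of $G_i$ has almost invariant vectors if and only if $\|\tau(\mu_i)\|=1$ [BHV, Appendix G]. We also use that induction preserves direct sums and weak containment [BHV, Appendices E and F].

**Lemma 3.1.** A representation $\tau$ of $G_i$ with values in a finite von Neumann algebra is trivial. In particular, finite-dimensional representations of $G_i$ are trivial.

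*Proof.* For a normal tracial state $\mathrm{tr}$, the function $\mathrm{tr}\circ\tau$ is continuous and conjugation invariant. It therefore equals $1$ at every $u$ whose conjugates accumulate at $e$. Normal traces separate positive elements from zero, so $\tau(u)=1$. These elements $u$ include the unipotent radicals of parabolic subgroups, which generate $G_i$ [Ma, Chapter I]. ∎

It follows that $G$ has no proper closed subgroup of finite index, so lattices commensurable with $\Gamma$ are irreducible. Irreducibility makes each $G_i$ ergodic on $Y$. By Lemma 3.1, $L^2_0(Y)$ then has no nonzero finite-dimensional $G_i$-invariant subspace.

The first assertion of the next proposition is essentially known (see [KS] and [BS1, §4]). We derive it from the congruence case.

**Proposition 3.2.** There is $\theta\in(0,1)$ with $\|\sigma(\mu_i)\|\le\theta$ for all $i$. For any such $\theta$ and every finite-index subgroup $\Gamma'<\Gamma$, each $\mu_i$ has norm at most $\theta^{1/5}$ on $L^2_0(\Gamma'\backslash G)$.

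*Proof.* We prove the second assertion first. Let $V=\ell^2(\Gamma/\Gamma')$, so that $I(V)\cong L^2(\Gamma'\backslash G)$. Let $E$ be the spectral subspace of $A_i$ for $[\theta^{1/5},1]$. For orthonormal $F_1,\dots,F_N\in E$ we have $\sum_j|F_j|^2\le(\dim V)\,Q$ pointwise. Lemma 2.2 gives
$$N\le C_2(\dim V)N^{2/5},$$
so $E$ is finite-dimensional. For $k\ne i$, the group $G_k$ preserves $E$, hence acts trivially on it. By ergodicity, $E$ consists of constants.

The first assertion is therefore invariant under commensurability. It is also invariant under passing between $G$ and $G/Z$ for a finite central subgroup $Z$, because $\Gamma$ may be replaced by $\Gamma Z$. By Margulis' arithmeticity theorem [Ma, Chapter IX], we may assume that $\Gamma$ is an $S$-congruence subgroup of a simply connected, absolutely almost simple group $\mathbf H$ over a number field $k$, with $G_i=\mathbf H(k_{v_i})$.

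By strong approximation, $L^2(Y)$ embeds in $L^2(\mathbf H(k)\backslash\mathbf H(\mathbb A_k))$. Clozel's theorem [Cl, Theorem 3.1] says that the trivial representation of $\mathbf H(k_v)$ is isolated in the spectrum of the latter space. Together with ergodicity, this proves the first assertion. ∎

Thus (H) holds with $(H_1,H_2)=(G_i,G_k)$ for all $i\neq k$.

**Proposition 3.3.** For every representation $V$ of $\Gamma$, the representation $I(V_1)$ has the following properties.

- **(a)** For every $i$, it has no nonzero $G_i$-invariant vector.
- **(b)** For all $i\ne k$, the operator $A_iA_k$ has norm at most $\kappa$ on it.

*Proof.* We have $I(V)=I(V_0)\oplus I(V_1)$. The subspace $I(V)^{G_i}$ is flat by ergodicity, and it is $\mathcal M'$-invariant. By Lemma 2.6 it lies in $I(V_0)$, which proves (a).

By Theorem 2.5 and Lemma 2.6, the projection $1_{[\kappa,1]}(A_i)1_{[\kappa,1]}(A_k)$ vanishes on $I(V_1)$. The joint spectral theorem gives (b). ∎

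**Proof of Theorem A(1).** Suppose that no pair $(S,\varepsilon)$ works. Then there are representations $V^{(n)}$ such that $V'=\bigoplus_nV^{(n)}_1$ has almost invariant vectors. So $I(V')$ weakly contains $I(\mathbb C)=L^2(Y)$, which contains the constants. Hence $\|A_1A_2\|=1$ on $I(V')$, contradicting (b). ∎

This argument uses only (H). So Theorem A(1) holds for every lattice in a product of locally compact groups that satisfies (H).

**Proof of Theorem A(2).** The set $\Omega=\{\tau\in\widehat G:\|\tau(\mu_1)\tau(\mu_2)\|>\kappa\}$ is an open neighbourhood of the trivial representation.

Let $\tau\in\Omega$. By (1), $I(\tau|_\Gamma)=\tau\oplus(\sigma\otimes\tau)$, and by Proposition 2.4, $\|A_1\|\le\lambda<\kappa$ on the second summand. So the closed span of $G\cdot W$ is exactly the first summand. This shows that $\tau|_\Gamma$ determines $\tau$. Lemma 2.6 gives $\tau(G)\subset\tau(\Gamma)''$, so $\tau|_\Gamma$ is irreducible. Restriction is therefore a continuous injection $\Omega\to\widehat\Gamma$.

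Let $\Omega'\subset\Omega$ be open. We claim that its image is
$$\{\rho\in\widehat\Gamma:\ I(\rho)\text{ weakly contains some }\tau\in\Omega'\}.$$
This set is open by continuity of induction, and it contains the image by (1).

Conversely, let $\rho$ and $\tau$ be as in the display. Proposition 3.3(b) and irreducibility force $V=V_0$. So $\rho=\tau'|_\Gamma$ for some $\tau'\in\widehat G$. The irreducible representation $\tau$ is weakly contained in $\tau'$ or in $\sigma\otimes\tau'$, and Proposition 2.4 excludes the second case. Points of $\widehat G$ are closed, since $G$ is CCR by theorems of Harish-Chandra and Bernstein. Hence $\tau=\tau'$. ∎

**Remark (two factors are needed).** Let $\Gamma=\mathrm{SL}_2(\mathbb Z[1/p])$ and $G=\mathrm{SL}_2(\mathbb R)\times\mathrm{SL}_2(\mathbb Q_p)$. Take a free subgroup $\Lambda$ of finite index in $\mathrm{SL}_2(\mathbb Z)$, and characters $\chi_n\to1$ of $\Lambda$ of infinite order. Put $V=\bigoplus_n\mathrm{Ind}_\Lambda^\Gamma\chi_n$.

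Then $V$ weakly contains $\ell^2(\mathrm{SL}_2(\mathbb Q_p)/\mathrm{SL}_2(\mathbb Z_p))$, so $I(V)$ has almost invariant vectors for $\mathrm{SL}_2(\mathbb R)$. Yet no nonzero subrepresentation of $V$ extends to $G$. Such a subrepresentation would contain a $\chi_n$-eigenvector for some $n$. By the Howe–Moore theorem this vector would be $\mathrm{SL}_2(\mathbb R)$-invariant. Then $\chi_n$ would be $p$-adically continuous, hence of finite order.

## 4. Proof of Theorem B

In this section $\Gamma$ is cocompact or $G$ is a Lie group. We follow the strategy of [BS1], with Proposition 3.3 in place of property (T). Write $\bar H$ for reduced cohomology. Every irreducible representation of $G$ has the form $\tau=\tau_1\otimes\dots\otimes\tau_l$. Put
$$r(\tau)=\sum_{i:\ \tau_i\text{ nontrivial}}r_i .$$

We use the following known results, none of which assumes property (T).

- **(F1)** If $\tau$ is irreducible, then $H^j_c(G,\tau)=0$ for $j<r(\tau)$. This combines the vanishing theorems of Borel–Wallach, Zuckerman and Casselman with the Künneth formula [BW, Chapters V, XI and XII]; see also [BS1, §5].
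- **(F2)** If $\bar H^j_c(G,\tau_x)=0$ for almost every $x$, then $\bar H^j_c(G,\int^\oplus\tau_x)=0$ [Bl, Theorem 7.2].
- **(F3)** The natural continuous map $H^j_c(G,I(V))\to H^j(\Gamma,V)$ is an isomorphism if $\Gamma$ is cocompact (Shapiro's lemma [Bl]). It is surjective for $j<r$ if $G$ is a Lie group ([BS1, §6], which relies on [LY]).
- **(F4)** If $G$ is a Lie group and $U$ is a representation of $G$, then $H^j_c(G,U)\to H^j(\Gamma,U)$ is an isomorphism for $j<r$ [BS1, Theorem C].

Facts (F1)–(F3) give, for $j<r$:

> (∗) If almost every irreducible constituent $\tau$ of $I(V)$ has $r(\tau)>j$, then $\bar H^j(\Gamma,V)=0$.

**Proposition 4.1.** If $I(V)$ has properties (a) and (b) of Proposition 3.3, then $H^j(\Gamma,V)=0$ for all $j<r$.

*Proof.* By (a), almost every constituent of $I(V)$ has $r(\tau)=r$. So $\bar H^j(\Gamma,V)=0$ for $j<r$, by (∗). It remains to show that these cohomology groups are Hausdorff.

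We claim that every irreducible $\tau$ weakly contained in $I(V)$ has
$$r(\tau)\ge r-1. \tag{4}$$
By (b), at most one $\tau_i$ is trivial. If $\tau_i$ is trivial, then $I(V)$ has almost invariant vectors for $G_i$, but by (a) it has no invariant ones. So $G_i$ fails property (T), and $r_i=1$ by Kazhdan's theorem. This proves (4).

The group $\Gamma$ is of type $FP_\infty$ (Raghunathan, Borel–Serre). Fix a resolution of $\mathbb C$ by finitely generated free $\mathbb C\Gamma$-modules. Then $H^*(\Gamma,V)$ is computed by a complex $d_j:V^{n_j}\to V^{n_{j+1}}$. The Laplacian $\Delta_j=d_j^*d_j+d_{j-1}d_{j-1}^*$ is given by a matrix over $\mathbb C\Gamma$, and $\ker\Delta_j\cong\bar H^j(\Gamma,V)$.

Let $j\le r-2$, and suppose that $\Delta_j$ is not invertible. Then some state on the C\*-algebra $M_{n_j}(C^*(\rho(\Gamma)))$ vanishes on $\Delta_j$. Its GNS construction gives a representation $V'$ of $\Gamma$, weakly contained in $V$, on which $\Delta_j$ has nonzero kernel. But $I(V')$ is weakly contained in $I(V)$. By (4), almost every constituent of $I(V')$ has $r(\tau)\ge r-1>j$. So $\bar H^j(\Gamma,V')=0$ by (∗), a contradiction.

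Thus $\Delta_j$ is invertible for $j\le r-2$. For $c\perp\ker d_j$ we have $\|d_jc\|^2=\langle\Delta_jc,c\rangle$, so $d_j$ has closed range. Hence $H^{j}(\Gamma,V)=\bar H^{j}(\Gamma,V)=0$ for all $j\le r-1$. ∎

**Proof of Theorem B.** Propositions 3.3 and 4.1 give $H^j(\Gamma,V_1)=0$ for $j<r$. It remains to show that $H^j_c(G,V_0)\to H^j(\Gamma,V_0)$ is an isomorphism. For Lie groups this is (F4).

Suppose that $\Gamma$ is cocompact, and put $U=\sigma\otimes V_0$. By (1) and (F3),
$$H^j(\Gamma,V_0)=H^j_c(G,V_0)\oplus H^j_c(G,U),$$
where the first summand is included by restriction. In the same way, $H^j_c(G,U)$ is a direct summand of $H^j(\Gamma,U)$.

By Proposition 2.4, every $A_i$ has norm at most $\lambda$ on $I(U|_\Gamma)\cong\sigma\otimes V_0\otimes L^2(Y)$. So this representation satisfies (a) and (b). Proposition 4.1 gives $H^j(\Gamma,U)=0$ for $j<r$, and hence $H^j_c(G,U)=0$. ∎

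## 5. Proofs of the corollaries

**Proof of Corollary C.** If $\mathcal M$ is finite, Lemma 3.1 shows that $G$ acts trivially on $V_0$. Thus $V_0=V^\Gamma$, and (1) follows from Theorem A(1).

For (2), character rigidity of higher rank lattices is invariant under commensurability and central extensions [DGGHL, §4]. So we may assume that $\Gamma$ is $S$-arithmetic, as in the proof of Proposition 3.2.

Let $\varphi$ be an extremal trace with GNS representation $\tau$. Then $\mathcal N=\tau(\Gamma)''$ is a finite factor. By the charmenability theorem [BBHP, Theorem A], either $\varphi$ is supported on the amenable radical of $\Gamma$, which is its centre, or $\mathcal N$ is amenable.

In the second case $\tau\otimes\bar\tau$ has almost invariant vectors [Be]. It generates a subalgebra of the finite algebra $\mathcal N\,\bar\otimes\,\overline{\mathcal N}$. By Theorem A(1) and the first paragraph, it has a nonzero invariant vector. This vector is a Hilbert–Schmidt operator commuting with $\tau$, so $\tau$ has a nonzero finite-dimensional subrepresentation. The factor $\mathcal N$ acts faithfully on it. Hence $\mathcal N$ is a matrix algebra and $\varphi$ comes from its normalized trace. ∎

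**Proof of Corollary D.** We first show that $V_0=V^\Gamma$ when $V=\ell^2(X)$ for a countable $\Gamma$-set $X$. An extendable projection restricts to an extendable projection on each subrepresentation, so we may assume that $X=\Gamma/\Lambda$. If $X$ or $\Lambda$ is finite, then $\mathcal M$ is finite and Corollary C applies.

Suppose that both are infinite and that $V_0\ne0$. The projection of the cyclic vector $\delta_\Lambda$ to $V_0$ is nonzero, and it is fixed by the unbounded subgroup $\Lambda$. By the Howe–Moore theorem, $V_0$ contains a nonzero vector $w$ fixed by some $G_i$. The orbit map $g\mapsto gw$ then factors continuously through the connected group $L=G/G_i$.

Let $X_w\subset X$ be the finite nonempty set on which $|w|$ is maximal. Any $\gamma$ with $\|\gamma w-w\|$ small enough preserves $X_w$. So there is an open neighbourhood $O$ of $e$ in $L$ such that the stabilizer $\Gamma'$ of $X_w$ contains every element of $\Gamma$ with image in $O$.

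Since $\Gamma$ has dense image in $L$ and $L$ is connected, $\Gamma'$ also has dense image. For each $\gamma\in\Gamma$ there is then $\gamma'\in\Gamma'$ such that $\gamma'^{-1}\gamma$ has image in $O$. Thus $\Gamma'=\Gamma$, which is impossible because $X$ is infinite and transitive. This proves $V_0=V^\Gamma$.

For (1), apply Theorem A(1) to the projection $v$ of $1_D$ onto $(V^\Gamma)^\perp$. It satisfies $\|v\|^2\ge|D|/2$ and $\|sv-v\|^2=|sD\,\triangle\, D|$. In particular, an infinite transitive $\Gamma$-set has no Følner sets.

For (2), since $r\ge2$, Theorem B gives
$$H^1(\Gamma,\ell^2(X))\cong H^1_c(G,V^\Gamma)=\mathrm{Hom}_c(G,V^\Gamma)=0$$
for every countable $\Gamma$-set $X$. Let $\Gamma$ act on a CAT(0) cube complex with base vertex $o$, and let $\mathfrak h_x$ be the set of half-spaces containing a vertex $x$. The cocycle $\gamma\mapsto1_{\mathfrak h_{\gamma o}}-1_{\mathfrak h_o}$ takes values in $\ell^2$ of a countable invariant set of half-spaces. Its squared norm is twice the combinatorial distance from $o$ to $\gamma o$. It is a coboundary, hence bounded. ∎
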